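\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Bb}{\overline{\mathrm{Bun}}}
\newcommand{\Bt}{\widetilde{\mathrm{Bun}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ov}{\hat{\mathcal O}_{\mathrm{vir}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
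\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\pt}{\mathbf p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\title[Symplectic duality for the constant term]{Symplectic duality for the constant term:\\ all characters and all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The constant term of a geometric Eisenstein series is the cohomology of a stack of twisted quasimaps. For the mirabolic series of $GL_{n+1}$, Chaban identified it with local cohomology on the symplectic dual surface, outside an exceptional set of parameters. We show that there are no exceptions. We then prove the duality for the Borel series of any reductive group with simply connected derived group, in every genus, for every character and at every $T$-bundle. The constant term is the local cohomology of a spinor bundle on a fixed locus in the dual Springer resolution, as a module over the Lie superalgebra $H^*(C,\fg_\chi)$. Whittaker reduction extends the result to the Braverman--Gaitsgory series induced from a character of any Levi subgroup.
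\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The geometric Eisenstein series}
Let $C$ be a smooth projective curve of genus $g$ over $\mathbb F_q$, and let $G$ be a split reductive group with Borel subgroup $B=TN$. As in \cite{BG}, we assume that the derived group of $G$ is simply connected. A geometric Eisenstein series is a complex on $\Bun_G$ obtained by direct image from a compactification of $\Bun_P$. Its constant term at a $T$-bundle $\cM$ is its compactly supported cohomology along the fiber $\Bun_N^{\cM}$ of $\Bun_B\to\Bun_T$.

The trace of Frobenius on this space is a sum, indexed by the Weyl group, of products of $L$-functions. Symplectic duality reads this sum as a fixed point formula on a dual variety, and predicts that the space itself is the local cohomology of a spinor bundle there. The substance of the prediction lies in the action of modification operators, which records how the terms of the sum are glued together.

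Kazhdan and Okounkov \cite{KO} formulated this picture, proved it for $PGL_2$, and pointed to the problem of other groups. Chaban \cite{Ch} treated the mirabolic series of $GL_{n+1}$. For $C=\mathbb P^1$, an action of the dual Lie algebra on the intersection cohomology of quasimaps was constructed in \cite{FK,FFKM}, and a description by local cohomology on the nilpotent cone was conjectured in \cite{FFKM}. There are related actions of Yangians on the cohomology of Quot schemes \cite{MN,Ka}, and of Coulomb branches on the critical cohomology of quasimaps from $\mathbb P^1$ to quiver varieties \cite{BT}.

\subsection{Main results}
\subsubsection{The mirabolic series}
Let $G=GL_{n+1}$ and $\vec\cM=(\cM_1,\dots,\cM_{n+1})$. The stack $QM\vec N$ classifies iterated extensions $\cV$ of the line bundles $\cM_k$ together with a rank one subsheaf $\cL\subset\cV$. A rank one local system $\chi_0$ on $C$ defines a local system $\chi$ on $QM\vec N$, by pullback along $\det\cV\otimes\cL^{-n-1}$. The cohomology of $\chi$ is a module over an algebra $\mathcal A_\chi$, generated by tautological classes and by the operators $e\langle\alpha\rangle$, $f\langle\beta\rangle$ of the correspondence $\cL\mapsto\cL(-x)$. The dual variety $X^\vee$ is the minimal resolution of the surface $xy=\eta^{n+1}$.

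The main theorem of \cite{Ch} describes this module, but excludes certain $\vec\cM$ when $\chi_0^{n+1}\ne1$. We remove the restriction. The notation in the following statement is that of \cite{Ch}.

\begin{theorem}[Dual description, mirabolic series]\label{thm:mir}
For every $\chi_0$ and every $\vec\cM$ there is an isomorphism of $\mathcal A_\chi$-modules
\[
\hat H^*_c(QM\vec N,\chi)\cong H^*_L\big((X^\vee)^{\pi_1^g},\Ov\otimes\cO(\vec\cM)\big).
\]
\end{theorem}

According to \cite[Propositions 7.14, 7.15]{Ch}, the isomorphism fails at the excluded parameters. Theorem~\ref{thm:mir} corrects that assertion; see Remark~\ref{rem:error}.

\subsubsection{Arbitrary groups}
Let $\check G\supset\check T$ be the dual group and torus, let $\fg=\operatorname{Lie}\check G$, and let $\chi$ be any $\check T$-local system on $C$. Put
\[
QM=\Bb_B\times_{\Bun_G}\Bun_N^{\cM},\qquad \fG=H^*(C,\fg_\chi).
\]
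We write $\hat H^*_c(QM,\chi)$ for the centered cohomology of $QM$ with coefficients in $\IC_{\Bb_B}$ twisted by $\chi$. The dual variety is now $X^\vee=T^*(\check G/\check B^-)$. Let $(X^\vee)^\chi$ be the fixed locus of the geometric monodromy of $\chi$, and let $L$ be the union of the conormal bundles to the Schubert cells. The spinor bundle $\Ov$ and the line bundle $\cO(\cM)$ are defined in Section~\ref{sec:dual}.

\begin{theorem}[Dual description, Borel series]\label{thm:borel}
The Lie superalgebra $\fG$ acts on the geometric Eisenstein series of $\chi$. For every $\cM$ there is an isomorphism of graded $\fG$-modules
\[
\hat H^*_c(QM,\chi)\cong H^*_L\big((X^\vee)^\chi,\Ov\otimes\cO(\cM)\big),
\]
where the right side is graded by dilations. It is the specialization of an isomorphism between $T$-equivariant cohomology and local cohomology on the Grothendieck--Springer family. The latter isomorphism is unique up to one scalar for each component of $(X^\vee)^\chi$.
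\end{theorem}

There is no condition on $g$, $\chi$ or $\cM$. The fixed locus can have several components of positive dimension. The proof shows that the constant term splits according to these components, and determines all extensions within each one. We compare lattices along root hyperplanes, in the manner of \cite{AJS,GKM}, and construct the comparison map by completing at a regular nilpotent element.

\subsubsection{Arbitrary parabolic subgroups}
Let $P\supset B$ have Levi subgroup $M$, and let $\chi$ take values in the center of $\check M$. Define $QM_P$ using the compactification $\Bt_P$, which underlies the Eisenstein functor of \cite{BG}. Let $X_P^\vee$, $L_P$ and $\mathcal A_P$ be the Whittaker reductions of $X^\vee$, $L$ and $U(\fG)$ by a maximal unipotent subgroup of $\check M$; see Section~\ref{sec:par}.

\begin{theorem}[Dual description, parabolic series]\label{thm:par}
For all $P$, $\chi$ and $\cM$ there is an isomorphism of $\mathcal A_P$-modules
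\[
\hat H^*_c(QM_P,\chi)\cong H^*_{L_P}\big((X_P^\vee)^\chi,\Ov\otimes\cO(\cM)\big).
\]
Its two sides are the Whittaker coinvariants of the two sides of Theorem~\ref{thm:borel}.
\end{theorem}

The series in Theorem~\ref{thm:mir} comes from the other Drinfeld compactification, $\Bb_P$. For $\Bb_P$ one expects the dual variety to be a Slodowy variety. We obtain this only in the Borel and mirabolic cases.

\subsection{Organization}
Section~\ref{sec:qm} stratifies the quasimap stack and proves Theorem~\ref{thm:mir}. Section~\ref{sec:alg} constructs the action of $\fG$. Section~\ref{sec:dual} computes the local cohomology of the dual variety. Section~\ref{sec:comp} matches the associated graded modules and solves the extension problem, proving Theorem~\ref{thm:borel}. Section~\ref{sec:par} deduces Theorem~\ref{thm:par}.

\section{The stack of quasimaps}\label{sec:qm}

In this section we compute the cohomology of the attracting strata while $\cM$ varies. For the mirabolic series this already settles the extension problem.

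\subsection{Notation and conventions}
Cohomology, $\Ext$ groups and isomorphisms of local systems are taken over $\overline{\mathbb F}_q$. We enlarge $\mathbb F_q$ when convenient, omit Tate twists, and normalize rank one local systems on $C$ to have finite order. Fix a point $p\in C$, with class $\pt\in H^2(C)$, and put $\tau=c_1(TC)$.

Let $W$ be the Weyl group and $\Lambda=X_*(T)$. Write $\fg=\fn_-\oplus\ft\oplus\fn_+$, with roots $\Phi\subset\Lambda$, root vectors $e_\gamma$, and half-sum of positive roots $\rho$. The coroot $h_\gamma\in\ft$ is a root of $G$. Put
\[
S=H^*(BT)=\Sym\ft,\qquad Q=\operatorname{Frac}S,\qquad \delta=\prod_{\alpha>0}h_\alpha,\qquad m=\deg\cM\in\Lambda .
\]
A weight $\mu$ and a representation $V$ of $\check G$ give local systems $\chi^\mu$ and $V_\chi$ on $C$. Let $\cL_\chi$ be the character sheaf on $\Bun_T$ with $\cL_\chi(\cF_T(\mu x))=\chi^\mu_x\otimes\cL_\chi(\cF_T)$. The roots $\gamma$ with $\chi^\gamma$ trivial form the root system $\Phi_\chi$ of the connected centralizer $\check H$ of $\chi$. Let $\fh$ be its Lie algebra and $W_\chi$ its Weyl group. Then
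\[
\fG=\fh\oplus\fG^1\oplus\fh\pt,\qquad \dim H^1(C,\chi^\gamma)=\begin{cases}2g,&\gamma\in\Phi_\chi,\\ 2g-2,&\gamma\notin\Phi_\chi.\end{cases}
\]
We put $\fN_\pm=H^*(C,\fn_{\pm,\chi})$.

Call a bounded complex on a component of $\Bun_T$ \emph{$\chi'$-isotypic} if its cohomology sheaves are successive extensions of $\cL_{\chi'}$.

\begin{lemma}\label{lem:iso}
An iterated extension of isotypic complexes is canonically the direct sum of its isotypic parts. Morphisms of any degree between such complexes preserve these parts.
\end{lemma}
\begin{proof}
A component of $\Bun_T$ is the product of an abelian variety and $BT$. A nontrivial rank one local system on an abelian variety has no cohomology. Hence $\Ext^*(\cL_{\chi'},\cL_{\chi''})=0$ for $\chi'\not\cong\chi''$.
\end{proof}

\subsection{The mirabolic series}
\begin{proof}[Proof of Theorem~\ref{thm:mir}]
Put $\psi=\chi_0^{n+1}$. The case of trivial $\psi$ is \cite[Theorem 1]{Ch}, so assume that $\psi$ is nontrivial. Let $\mathrm{Attr}(k)$ be the stratum on which $\cL$ lies in the step $\cV^{(k)}$ of the flag but not in $\cV^{(k-1)}$.

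By \cite[Proposition 7.1]{Ch}, for every $\vec\cM$ the direct sum of the cohomologies of the strata is isomorphic, as an $\mathcal A_\chi$-module, to the right side of the theorem. Explicitly, the $k$-th summand on either side is a shift of $\bigwedge H^1(C,\psi)$, and tautological classes of positive degree act by zero. The operator $e\langle\alpha\rangle$ is exterior multiplication for $k=n+1$, the operator $f\langle\beta\rangle$ is contraction for $k=1$, and both vanish otherwise. It remains to split the filtration by strata.

Let $\mathcal Q_d$ be the smooth stack of all pairs $\cL\subset\cV$ with $\deg\cL=-d$, and let $E_d$ be the direct image of $\chi$ on $\Bun_G$. Pull $E_d$ back to $\Bun_B$ and take the direct image with compact supports to $\Bun_T$. We get a complex $\mathcal K_d$ whose stalk at $\vec\cM$ is $H^*_c(QM\vec N_d,\chi)$.

Every generator of $\mathcal A_\chi$ comes from morphisms $E_d\to E_{d'}[j]$. Indeed, the generators are built from cup products, integration over $C$, and the restriction and Gysin maps of the closed embedding
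\[
C\times\mathcal Q_d\to C\times\mathcal Q_{d+1},\qquad (x,\cL)\mapsto(x,\cL(-x)).
\]
This embedding is the zero locus of a regular section, and the virtual Gysin map on $QM\vec N$ is the base change of its Gysin map. So the generators act by morphisms between the complexes $\mathcal K_d$.

On the $k$-th stratum we have $\cL=\cM_k(-D)$ with $D\in S^jC$, where $j=d+\deg\cM_k$. For fixed $(\vec\cM,D)$ the stratum is a tower of vector bundle stacks. At step $k$ one chooses an extension of $\cM_k|_D$ by $\cV^{(k-1)}$, and at each other step $l$ an extension of $\cM_l$ by $\cV^{(l-1)}$. Its contribution to $\mathcal K_d$ is therefore a shift of
\[
\chi_0(\cM_1\otimes\dots\otimes\cM_{n+1})\otimes\psi(\cM_k)^{-1}\otimes R\Gamma(S^jC,\psi^{(j)}).
\]
Since $\psi$ is nontrivial, these complexes are isotypic for $n+1$ different characters. By Lemma~\ref{lem:iso}, $\mathcal K_d$ is their direct sum and all generators preserve the summands. Now take the stalk at $\vec\cM$.
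\end{proof}

\begin{remark}\label{rem:error}
The parameters $n=1$, $g=2$, $\cM_1=\cM_2=\cO$ are excluded in \cite{Ch}. The relevant locus $\cL=K_C^{-1}$ is the hypersurface
\[
\{\beta(s_2)=0\}\subset H^1(\cO)\times\mathbb P\big(H^0(K_C)^{\oplus2}\big),
\]
with coordinates $(\beta,[s_1:s_2])$. Proposition 7.15 of \cite{Ch} states that $\eta$ sends its fundamental class to the class of $\{s_2=0\}$. However, the hyperplane $s_2\in\langle s_0\rangle$ cuts out a second component, on which $\beta(s_0)=0$. That component is nonzero in the Borel--Moore homology of the open stratum, which is an affine bundle over $\mathbb P^1$.
\end{remark}

\subsection{Attracting strata}
We return to general $G$. A point of $\Bb_B$ consists of a $G$-bundle $\cF$, a $T$-bundle $\cF_T$, and a system of Pl\"ucker maps. Let $\Bb_B^\nu$ be the component with $\deg\cF_T=\nu$, and let $E^\nu$ be the direct image of $\IC\otimes\cL_\chi$ from it to $\Bun_G$. We give $E^\nu$ the \emph{weight} $\nu+(2g-2)\rho$.

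It will be useful to vary the Borel subgroup in the constant term. For $B'=TN'$, with positive system $\Phi'_+\subset\Phi$, put
\[
\sH(B')=\bigoplus_\nu H^*_{c,T}\big(\Bun_{N'}^{\cM},E^\nu\big)\big[\dim\Bun_{N'}^{\cM}-\dim\Bun_G\big],\qquad \sH=\sH(B).
\]
The space $\hat H^*_c(QM,\chi)$ is defined like $\sH$, without equivariance.

Let $\mathrm{Attr}(w)$ be the stratum of quasimaps whose generic point lands in $N'wB/B$, and let $\sH_w(B')$ be its contribution to $\sH(B')$. Letting $\cM$ vary, we obtain a complex $\mathcal K^\nu_w$ on a component of $\Bun_T$. Put $\epsilon_\gamma=1$ if $w\gamma\in\Phi'_+$, and $\epsilon_\gamma=0$ otherwise.

\begin{proposition}\label{pr:strata}
The complex $\mathcal K_w^\nu$ is pure and $w\chi$-isotypic. The $S$-module $\sH(B')$ has a filtration with subquotients $\sH_w(B')$, in which open unions of strata give submodules. We have $\sH/\ft\sH=\hat H^*_c(QM,\chi)$. As a module graded by weight and degree,
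\begin{equation}\label{eq:char}
\sH_w(B')\cong Sv_w\otimes\bigotimes_{\gamma>0}\Sym\big(H^*(C,\chi^{-\gamma})[2\epsilon_\gamma]\big).
\end{equation}
Here the generators of the $\gamma$-th factor have weight $-\gamma$, and $v_w$ has weight and degree
\begin{equation}\label{eq:top}
\lambda_w=w^{-1}m+(2g-2)\rho,\qquad \deg v_w=(2g-2)\sum_{\gamma>0}\epsilon_\gamma .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: Purity.} Add a level structure along $rp$, with $r\gg0$. Then a quasi-compact open substack of $\Bun_G$ containing the image of $\Bun^m_{B'}$ becomes a scheme $U$. Let $\mathbb G_m$ act on the level structure through a regular $B'$-dominant cocharacter. As in \cite[\S4.7]{DG}, the $T$-bundles of degree $m$ with level structure form a component of the fixed locus, and its attractor consists of the $B'$-bundles with level structure.

The pullback of $\Bb^\nu_B$ to $U$ is projective over $U$. Its fixed locus over this component is a disjoint union of pieces indexed by $w$, proper over the component, whose attractors are the strata $\mathrm{Attr}(w)$. Hyperbolic restriction preserves purity \cite{Br,Ri}, and so does proper direct image. The level structure on $N'$ only contributes a shift. Hence $\mathcal K^\nu_w$ is pure.

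\emph{Step 2: The top weight.} On $\mathrm{Attr}(w)$ the extremal Pl\"ucker coordinates identify $\cF_T$ with $(w^{-1}\cM)(-D)$, where $D$ is a divisor with coefficients in the positive root cone. So $\nu\le w^{-1}m$. If equality holds, these coordinates have no zeros. The stratum is then $\Bun^{\cM}_{N'\cap wNw^{-1}}$, and it lies over $\Bun_B$. This is a tower of vector bundle stacks, so it contributes a single class $v_w$. With $n_\alpha=\langle m,h_\alpha\rangle+1-g$, the degree of this class is
\[
-2\sum_{\alpha\in\Phi'_+\cap w\Phi_+}n_\alpha-\sum_{\alpha\in w\Phi_-}n_\alpha+\sum_{\alpha\in\Phi'_+}n_\alpha .
\]
Since $n_\alpha+n_{-\alpha}=2-2g$, this gives \eqref{eq:top}.

\emph{Step 3: Traces.} By \cite[Theorem 1.12]{BFGM}, the trace function of $\sum_\nu z^\nu E^\nu$ is the classical Eisenstein series multiplied by $\prod_{\gamma>0}L(\chi^{-\gamma},q^{-1}z^{-\gamma})$. By the Gindikin--Karpelevich formula \cite{La}, the contribution of the cell $w$ to the classical constant term is its leading term multiplied by
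\[
\prod_{\gamma>0,\ \epsilon_\gamma=0}\frac{L(\chi^{-\gamma},z^{-\gamma})}{L(\chi^{-\gamma},q^{-1}z^{-\gamma})}.
\]
So, over every finite extension of $\mathbb F_q$, the complex $\bigoplus_\nu\mathcal K^\nu_w$ has the same traces as a shift of $\cL_{w\chi}$ tensored with the product of symmetric algebras in \eqref{eq:char}. Both complexes are pure of weight zero. By the Chebotarev theorem, their perverse cohomology sheaves have the same semisimplifications in each degree. Thus $\mathcal K^\nu_w$ is isotypic, with pure stalks of the stated dimensions. The equivariant spectral sequences and the long exact sequences of the stratification degenerate by weights.
\end{proof}

\subsection{Change of Borel subgroup}
A subscript $\fp$ will denote localization at a prime of $S$.

\begin{lemma}\label{lem:borel}
The spaces $\sH(B')\otimes_SQ$ can be identified, up to shifts and compatibly with all morphisms $E^\nu\to E^{\nu'}[j]$, in such a way that for any $B'$ and $B''$:
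\begin{enumerate}
\item[(a)] $\delta^j\sH(B')\subset\sH(B'')$ for some $j$ independent of the weight;
\item[(b)] $\sH(B')_\fp=\sH(B'')_\fp$ if $\fp=(h_\alpha)$ with $\alpha\in\Phi'_+\cap\Phi''_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a level structure along $rp$ changes the cohomology by a shift. For $r\gg0$ it replaces $\Bun^{\cM}_{N'}$ by a smooth affine variety $\mathsf Z$ that $T$ contracts to a point. So $\mathsf Z$ is a representation of $T$, with weight spaces $\mathsf Z_\alpha=H^1(C,\cM^{h_\alpha}(-rp))$ for $\alpha\in\Phi'_+$. The subspace $\mathsf Z_\alpha$ and its map to $\Bun_G$ come from the root subgroup, and do not depend on $B'$.

For a subrepresentation $\mathsf Z_0$, the Euler class of $\mathsf Z/\mathsf Z_0$ vanishes on $\mathsf Z\setminus\mathsf Z_0$. It therefore kills the kernel and cokernel of $H^*_{c,T}(\mathsf Z,E^\nu)\to H^*_{c,T}(\mathsf Z_0,E^\nu)$. Taking $\mathsf Z_0=0$ gives the identification and (a). Taking $\mathsf Z_0=\mathsf Z_\alpha$ gives (b).
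\end{proof}

\section{Algebra of correspondences}\label{sec:alg}

We construct the action of $\fG$ from the Hecke property and the determinant line bundle. This use of the determinant bundle goes back to \cite{Gi,BF}, and closely related commutator relations appear in \cite{Wa,Li}. We give a direct proof of the form that we need.

\subsection{The Hecke property}
Let $\sT_V\colon D(\Bun_G)\to D(C\times\Bun_G)$ be the Hecke functor. It is normalized so that, for a torus, $\sT_\mu\mathcal K(x,\cF)=\mathcal K(\cF(\mu x))$. Let $\mathcal Z\to C\times\Bun_G$ be the version of $\Bb_B$ in which the Pl\"ucker maps may have poles at $x$. Replacing $\cF_T$ by $\cF_T(\mu x)$ defines a closed embedding $i_\mu\colon C\times\Bb_B\to\mathcal Z$. Put $\mathcal I_\mu=i_{\mu*}(\Ql\boxtimes\IC)$. Braverman and Gaitsgory \cite[\S3]{BG} construct isomorphisms
\[
\sT_V(\mathcal I_0)\cong\bigoplus_\mu V_\mu\otimes\mathcal I_\mu .
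\]
These are natural in $V$. Their iterates are compatible with permutations of the points and with restriction to diagonals; see also \cite[\S\S5--6]{Ga}. Twisting by $\cL_\chi$ and pushing forward gives
\begin{equation}\label{eq:hecke}
\sT_V(E^\nu)\cong\bigoplus_\mu V_\mu\otimes\chi^\mu\boxtimes E^{\nu-\mu}.
\end{equation}
The algebra $\mathbb A=\bigoplus_\mu\prod_\nu\Ext^*(E^\nu,E^{\nu+\mu})$ acts on all constant terms.

\begin{proposition}\label{pr:action}
There is a homomorphism of graded Lie superalgebras $J\colon\fG\to\mathbb A$ with the following properties.
\begin{enumerate}
\item[(a)] If $u$ has weight $\gamma$, then $J(u)$ maps $E^\nu$ to $E^{\nu+\gamma}$. It is a K\"unneth component of the direct image of a morphism $\mathcal I_\mu\to\mathcal I_{\mu-\gamma}[2]$. In particular, it preserves the filtration by strata.
\item[(b)] For $h\in\ft$, the operator $J(h)$ acts on $E^\nu$ by $\langle\nu+(2g-2)\rho,h\rangle$. The operator $J(h\pt)$ comes from an endomorphism of $\IC$ whose restriction to $\Bun_B$ is $\langle c_1(\cF_T|_p),h\rangle$.
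\end{enumerate}
\end{proposition}

\subsection{Commutator and Casimir relations}
Fix a faithful self-dual representation $\varrho$ of $G$, and let $\kappa\in\ft\otimes\ft$ be its trace form on $\Lambda$. Let $\Omega\in\fg\otimes\fg$ be the invariant tensor with Cartan component $\kappa$, and let $\mathrm{Cas}$ be the corresponding Casimir element. Put $\varpi=c_1(\det R\Gamma(C,\varrho_{\cF}))\in H^2(\Bun_G)$. On $\Bun_B$, the Grothendieck--Riemann--Roch formula gives
\begin{equation}\label{eq:grr}
\varpi=\tfrac12\int_C\kappa\big(c_1(\cF_T),c_1(\cF_T)\big).
\end{equation}
The difference $c_V=\sT_V(\varpi)-\varpi$ is a natural transformation $\sT_V\to\sT_V[2]$. By \eqref{eq:hecke} it defines an element of $H^*(C,\End V_\chi)\otimes\mathbb A$ of degree two and weight zero. Let $\Delta\colon C\to C^2$ be the diagonal.

\begin{lemma}\label{lem:two}
In $H^*(C^2,\End V_\chi\boxtimes\End V'_\chi)\otimes\mathbb A$ we have $\sT_V(c_{V'})=c_{V'}+\Delta_*\Omega$.
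\end{lemma}
\begin{proof}
Let $\mathcal S$ be the Satake sheaf of $V\boxtimes V'$ on the Beilinson--Drinfeld Grassmannian over $C^2$, which classifies modifications from $\cF$ to $\cF'$. It is the direct image from each of the two convolution spaces. Call their intermediate bundles $\cF_1$ and $\cF_2$. The relative determinant bundles give an equivariant morphism
\[
\varepsilon=\varpi(\cF')-\varpi(\cF_1)-\varpi(\cF_2)+\varpi(\cF)\colon\ \mathcal S\to\mathcal S[2],
\]
which induces $\sT_V(c_{V'})-c_{V'}$. Off the diagonal the determinant bundle factorizes, so $\varepsilon$ vanishes there.

By local acyclicity over $C^2$, we have $\Delta^!\mathcal S[2]=\Delta^*\mathcal S$, and this is the Satake sheaf of $V\otimes V'$. Hence $\varepsilon$ is the Gysin image of some $\Omega_{V,V'}\in\End_{\check G}(V\otimes V')$, and
\[
\sT_V(c_{V'})-c_{V'}=\Delta_*\Omega_{V,V'}.
\]
This holds for every $\chi$, and for trivial $\chi$ it determines $\Omega_{V,V'}$. So $\Omega_{V,V'}$ is natural in both arguments, and it is symmetric because $\varepsilon$ is. Apply a third functor $\sT_U$, which fixes the right side, and let its point coincide with that of $\sT_V$. We get $\Omega_{U\otimes V,V'}=\Omega_{U,V'}+\Omega_{V,V'}$. By Tannakian duality, $\Omega_{V,V'}$ is the action of an invariant tensor in $\fg\otimes\fg$.

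Such a tensor is determined by its eigenvalues on products of highest weight vectors $v_\lambda\otimes v_\mu$. To find them, restrict to the modifications of a $T$-bundle by $\lambda x+\mu y$. Over these, both convolution maps are bijective and $\mathcal S$ has rank one. By \eqref{eq:grr}, $\varepsilon$ restricts to $\kappa(\lambda,\mu)[\Delta]$. So the tensor is $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:action}]
By Lemma~\ref{lem:two}, we have $\sT_V\sT_{V'}(\varpi)-\varpi=c_V+c_{V'}+\Delta_*\Omega$. Restriction to the diagonal gives $c_{V\otimes V'}=c_V+c_{V'}+\tau\Omega$. Therefore
\[
\mathsf x_V=c_V-\tfrac12\tau\,\mathrm{Cas}
\]
is natural in $V$ and additive on tensor products. It is thus the action of an element $\mathsf x\in\fG\otimes\mathbb A$.

The tensor $\boldsymbol\Omega=\Delta_*\Omega\in\fG\otimes\fG$ is invariant, and it is nondegenerate by Poincar\'e duality. So $\mathsf x=(1\otimes J)\boldsymbol\Omega$ for a unique linear map $J$. Since $c_V$ is a natural transformation, it commutes with $\sT_V(c_{V'})$. The Casimir terms are central, so in $\fG\otimes\fG\otimes\mathbb A$ we obtain
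\[
[\mathsf x^{13},\mathsf x^{23}+\boldsymbol\Omega^{12}]=0 .
\]
Invariance gives $[\boldsymbol\Omega^{13},\boldsymbol\Omega^{23}+\boldsymbol\Omega^{12}]=0$. Apply $J$ to the third factor of this identity and subtract. By nondegeneracy, $[J(u),J(u')]=J([u,u'])$.

Part (a) holds because $c_V$ is already defined on $\mathcal Z$, and so are the strata.

For (b), let $V$ be irreducible of highest weight $\lambda$, and consider the diagonal entry of $\mathsf x_V$ at $v_\lambda$. It comes from an endomorphism of $\mathcal I_\lambda$. Over $i_\lambda(C\times\Bun_B)$ the Hecke fiber is a single point, the modification that replaces $\cF_T$ by $\cF_T(\lambda x)$. By \eqref{eq:grr}, the entry of $c_V$ there is $\kappa(\lambda,c_1(\cF_T))+\frac12\kappa(\lambda,\lambda)\tau$. As $\mathrm{Cas}=\kappa(\lambda,\lambda+2\rho)$, the entry of $\mathsf x_V$ is $\kappa(\lambda,c_1(\cF_T)-\rho\tau)$. Its K\"unneth components give (b) for $h=\kappa(\lambda,\cdot)$, and these elements span $\ft$.
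\end{proof}

\section{The symplectic dual variety}\label{sec:dual}

In this section we define the dual $\fG$-module and describe its graded pieces as lattices in Verma modules.

\subsection{The symmetrised virtual structure sheaf}
Let $\mathcal B=\check G/\check B^-$, and let $\tilde X=\check G\times^{\check B^-}\fn_-^\perp$, where $\fn_-^\perp\subset\fg^*$. There are natural maps $\xi\colon\tilde X\to\fg^*$ and $\tilde X\to\ft^*=\Spec S$. The fibers of the second map are symplectic, with $\omega(u,u')=\langle\xi,[u,u']\rangle$ on the vector fields of $u,u'\in\fg$. The fiber over $0$ is $X^\vee$. Let $\cO(\cM)$ be the equivariant line bundle on $\mathcal B$ of weight $m$ at the base point.

The $\check T$-fixed locus consists of sections $p_w$ over $\ft^*$. They lie over the Borel subalgebras $\mathfrak b_w=w^{-1}\mathfrak b_-$, and $\xi(p_w(t))=w^{-1}t$. Each root occurs once in the relative tangent space at $p_w(t)$. The vector field of $e_\gamma$, or equivalently the differential of the function $e_\gamma$,
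\begin{equation}\label{eq:vanish}
\text{vanishes at }p_w(t)\iff w\gamma<0\text{ and }h_{w\gamma}(t)=0 .
\end{equation}
The components of $\tilde X^\chi$ correspond to the cosets $\mathfrak c\in W/W_\chi$. The component $Y_{\mathfrak c}$ contains the sections $p_w$ with $w\in\mathfrak c$. It is a Grothendieck--Springer resolution for $\check H$, and is proper over $\fh^*\times\ft^*$.

On $\tilde X^\chi$, decompose the relative tangent bundle of $\tilde X\to\ft^*$ under the monodromy as $\bigoplus_\psi\mathcal T_\psi$. Let $\mathcal T^v_\psi\subset\mathcal T_\psi$ be the part tangent to the fibers over $\mathcal B$. The form $\omega$ and the cup product make
\[
\mathcal E=\bigoplus_\psi\mathcal T_\psi\otimes H^1(C,\psi)
\]
an orthogonal bundle. The $\mathcal T^v_\psi$ give a maximal isotropic subbundle $\mathcal E^v$. Following \cite{KO,Ch}, we use the spinor bundle
\[
\Ov=\big(\mathrm{Cliff}(\mathcal E)/\mathrm{Cliff}(\mathcal E)\,\mathcal E^v\big)\otimes\bigotimes_\psi(\det\mathcal T^v_\psi)^{h^1(\psi)/2},\qquad F=\Ov\otimes\cO(\cM).
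\]
We grade $F$ by dilations. Linear functions on $\fg^*$ and $\ft^*$ have degree two, and $H^1$ has degree one. The two line bundle factors are pulled back from $\mathcal B^\chi$ and placed in degree zero.

The algebra $\fG$ acts on $F$. The part $\fh$ acts through equivariance, and $\fh\pt$ acts by multiplication by functions. The part $\fG^1$ acts by Clifford multiplication, through the map $\fG^1\to\mathcal E$ given by vector fields. The formula for $\omega$ is exactly the relation for $[\fG^1,\fG^1]$.

\subsection{Local cohomology}
Put $\tilde L=\xi^{-1}(\fn_+^\perp)$ and $d=|\Phi_\chi^+|$. The fiber of $\tilde L$ over $0$ is $L$. The set $\tilde L\cap\tilde X^\chi$ is the union of the attracting cells $L_w$ of the sections $p_w$, for a regular dominant cocharacter of $\check T$. Let $U_w\cong\ft^*\times\mathbb A^{2d}$ be the preimage of the big cell of $\mathcal B^\chi$ centered at $\mathfrak b_w$. Then $L_w\subset U_w$ is the subspace with fiber weights $\Phi_\chi^+$, and has codimension $d$.

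It follows that local cohomology is concentrated in degree $d$, and that
\[
\sD=H^d_{\tilde L}(\tilde X^\chi,F)\quad\text{has a filtration with subquotients}\quad \sD_w=H^d_{L_w}(U_w,F).
\]
Elements that are larger in the Bruhat order give submodules, as for $\sH$. The weight spaces are free of finite rank over $S$, and the construction commutes with base change on $\ft^*$. In particular, $\sD/\ft\sD$ is the right side of Theorem~\ref{thm:borel}.

The order of pole filters $\sD_w$, with graded pieces
\begin{equation}\label{eq:pole}
\Gamma(L_w,\Sym^j\mathcal N\otimes\det\mathcal N\otimes F),
\end{equation}
where $\mathcal N$ is the normal bundle. So the top weight space has rank one, and the ranks of all weight spaces are those of $U(\fN_-)$.

Let $v_w$ be a homogeneous generator of the top weight space, and put $\Phi_w=\{\gamma>0:w\gamma>0\}$. The top spinor has weight $\frac12\sum_{\gamma>0}h^1(\chi^\gamma)\gamma$ and degree $\sum_{\gamma\in\Phi_w}h^1(\chi^\gamma)$. The line $\det\mathcal N$ has weight $-\sum_{\gamma\in\Phi_\chi^+}\gamma$ and degree $-2|\Phi_w\cap\Phi_\chi|$. The line $\cO(\cM)$ has weight $w^{-1}m$. Adding these, we see that $v_w$ satisfies \eqref{eq:top} for $B'=B$.

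\begin{lemma}\label{lem:local}
Let $t$ be any point of $\Spec S$, with residue field $\Bbbk(t)$.
\begin{enumerate}
\item[(a)] If no $e_\gamma$ with $\gamma<0$ vanishes at $p_w(t)$, then $v_w$ generates $\sD_w\otimes\Bbbk(t)$ under $\fN_-$.
\item[(b)] If no $e_\gamma$ with $\gamma>0$ vanishes at $p_w(t)$, then the only vectors of $\sD_w\otimes\Bbbk(t)$ killed by $\fN_+$ are the multiples of $v_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the fiber over $t$.

(a) At $p_w$, the functions from $\fN_-^2$ span the cotangent space of $L_w$, the vector fields from $\fN_-^0$ span $\mathcal N$, and $\fN_-^1$ spans the negative half of $\mathcal E$. The torus contracts $L_w$ to $p_w$. By the graded Nakayama lemma, $\fN_-^1$ and $\fN_-^2$ generate the piece $j=0$ of \eqref{eq:pole} from $v_w$. The vector fields then generate the other pieces.

(b) Near $p_w$ the functions from $\fN_+^2$ generate the ideal of $L_w$. The pieces \eqref{eq:pole} are torsion-free on $L_w$, so an invariant vector lies in the piece $j=0$. The vector fields from $\fN_+^0$ span the tangent space of $L_w$ at $p_w$, so an invariant section is determined by its value there. This value is killed by the positive half of $\mathcal E$, and is therefore a multiple of the top spinor.
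\end{proof}

\subsection{Lattices in Verma modules}
Let $\sV_w$ be the Verma module over $\fG\otimes Q$ whose generator $v_w$ is killed by $\fN_+$ and $\ft\otimes H^1(C)$, and satisfies
\begin{equation}\label{eq:verma}
h\,v_w=\lambda_w(h)v_w,\qquad (h\pt)\,v_w=w(h)v_w\qquad(h\in\ft).
\end{equation}
The vector $v_w\in\sD_w$ satisfies these relations; the odd ones hold by parity. Lemma~\ref{lem:local} at the generic point shows that $\sD_w\otimes Q=\sV_w$ and that $\sV_w$ is simple.

Taking the top component of $uy$, for $u\in U(\fN_+)$, identifies the vectors $y\in\sV_w$ with the $Q$-valued functionals in the graded dual of $U(\fN_+)$. Every $\fG$-stable $S$-lattice with top weight space $Sv_w$ lies between
\[
\sV_w^{\min}=U(\fN_-)Sv_w\qquad\text{and}\qquad \sV_w^{\max}=\{\text{$S$-valued functionals}\}.
\]

\begin{proposition}\label{pr:dual}
Let $\fp\subset S$ be a prime of height one. If $\delta\notin\fp$, then $(\sV_w^{\min})_\fp=(\sV_w^{\max})_\fp$. If $\fp=(h_\alpha)$ with $\alpha>0$, then $(\sD_w)_\fp$ equals $(\sV_w^{\min})_\fp$ for $w^{-1}\alpha<0$, and $(\sV_w^{\max})_\fp$ for $w^{-1}\alpha>0$.
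\end{proposition}
\begin{proof}
By \eqref{eq:vanish}, no $e_\gamma$ vanishes in the first case, and only $e_{-w^{-1}\alpha}$ vanishes in the second. When Lemma~\ref{lem:local}(a) applies, $\sV_w^{\min}\to\sD_w$ is surjective over the residue field. When (b) applies, $\sD_w\to\sV_w^{\max}$ is injective over the residue field. The weight spaces have equal ranks, so in each case the map is an isomorphism at $\fp$.
\end{proof}

\section{Comparison of the cohomologies}\label{sec:comp}

We first identify the graded pieces of $\sH$ and $\sD$. We then split $\sH$ according to the components of the fixed locus, and determine the extensions within one component.

\subsection{The associated graded module}
By Propositions~\ref{pr:strata} and \ref{pr:action}, the vector $v_w\in\sH_w(B')$ satisfies the relations of $\sV_w$. Since $\sV_w$ is simple and the ranks agree, $\sH_w(B')\otimes Q\cong\sV_w$.

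Let $I_w\subset\Sym(\ft\pt)\otimes S$ be the ideal generated by the elements $h\pt-w(h)$. It acts locally nilpotently on $\sV_w$. Distinct ideals $I_w$ become comaximal after inverting $\delta$. At $\fp=(h_\alpha)$, the ideals $I_w$ and $I_{w'}$ are comaximal unless $w'\in\{w,s_\alpha w\}$. So the filtrations on $\sH(B')$ and $\sD$ split canonically over $S[\delta^{-1}]$. Over $S_\fp$, these modules split into summands indexed by the pairs $\{w,s_\alpha w\}$.

\begin{proposition}\label{pr:graded}
There is an isomorphism of graded $\fG\otimes S$-modules $\sH_w\cong\sD_w$ taking $v_w$ to $v_w$.
\end{proposition}
\begin{proof}
Normalize each $\sH_w(B')\subset\sV_w$ by its top vector. If $\Phi'_+=w\Phi_-$, then \eqref{eq:char} is the bigraded character of $\sV_w^{\min}$, so $\sH_w(B')=\sV_w^{\min}$. If $\Phi'_+=w\Phi_+$, then likewise $\sH_w(B')=\sV_w^{\max}$.

Now let $\fp=(h_\alpha)$ with $\alpha\in\Phi'_+$. By the splitting into pairs, $\sH_w(B')_\fp$ is the intersection of $\sH(B')_\fp$ with $\sV_w$ if $w^{-1}\alpha<0$. It is the projection of $\sH(B')_\fp$ to $\sV_w$ if $w^{-1}\alpha>0$. By Lemma~\ref{lem:borel}(b), it is the same for all $B'$ with $\alpha\in\Phi'_+$.

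For $\alpha>0$, compare $B$ with whichever of $w\Phi_-$ and $w\Phi_+$ contains $\alpha$. Proposition~\ref{pr:dual} gives $(\sH_w)_\fp=(\sD_w)_\fp$. It gives the same equality at all other primes of height one. Free lattices that agree in codimension one are equal.
\end{proof}

\begin{proposition}\label{pr:blocks}
We have $\sH=\bigoplus_{\mathfrak c\in W/W_\chi}\sH_{\mathfrak c}$, where $\sH_{\mathfrak c}=\sH\cap\bigoplus_{w\in\mathfrak c}\sV_w$.
\end{proposition}
\begin{proof}
It suffices to show that the projectors preserve $\sH_\fp$ for each $\fp=(h_\alpha)$. So we must separate $w$ from $s_\alpha w$ when $\beta=w^{-1}\alpha\notin\Phi_\chi$.

Suppose that $G$ has connected center. Then the cocharacter $h_\beta$ of $\check T$ is injective, so $s_\beta\chi=\chi\cdot h_\beta(\chi^{-\beta})\not\cong\chi$. Hence $w\chi\not\cong s_\alpha w\chi$. Lemma~\ref{lem:iso} and Proposition~\ref{pr:strata} give a $\fG$-stable decomposition of $\sH$ separating these two terms.

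In general, embed $G$ in a group $G_1$ with the same derived group and connected center, and lift $\chi$ to its dual torus. This changes neither $QM$ nor the sheaf on it, so $\sH$ is obtained from the module for $G_1$ by base change. The decomposition into the $\sV_w$ is the decomposition by torus fixed components in the localization theorem, because the operators $J(h\pt)$ come from endomorphisms of $\IC$. It is therefore the same for both groups, and the splitting for $G_1$ gives the splitting for $G$.
\end{proof}

\subsection{Completion at a regular nilpotent element}
Fix a coset $\mathfrak c$. Until the end of this section, $\sH$ and $\sD$ denote the summands belonging to $\mathfrak c$, we write $Y=Y_{\mathfrak c}$, and all $w$ lie in $\mathfrak c$.

There is a unique $w_*\in\mathfrak c$ with $w_*\Phi^+_\chi\subset\Phi_-$. For any other $w$ there is a simple root $\beta$ of $\Phi^+_\chi$ with $w\beta>0$, and then $ws_\beta>w$. So $w_*$ is the largest element of $\mathfrak c$, and $\sH_{w_*}\subset\sH$ and $\sD_{w_*}\subset\sD$ are submodules.

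Both modules are modules over $R=\Sym(\fh\pt)\otimes S=\cO(\fh^*\times\ft^*)$. Let $I\subset R$ be the ideal generated by $\fN_+^2$, and put $R_w=R/(I,I_w)$. Let $\xi_*\in\fh^*$ take the value $1$ on $e_{-\beta}$ for each simple root $\beta$ of $\Phi_\chi^+$, and the value $0$ on $\ft$ and all other root vectors. Let $\fm$ be the maximal ideal of $(\xi_*,0)$. It contains $I$ and all $I_w$. Write $\hat R$ for the completion at $\fm$, and $\hat{\mathsf N}=\mathsf N\otimes_R\hat R$ for any $R$-module $\mathsf N$.

\begin{lemma}\label{lem:compl}
\begin{enumerate}
\item[(a)] If $w\ne w_*$, some element of $\fm$ acts invertibly on $(\sD_w)_\fm$.
\item[(b)] The map $\sD_w\to\hat\sD_w$ is injective. It remains injective modulo $h_\alpha$ if $\alpha>0$ and $w^{-1}\alpha\notin\Phi_\chi^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose a simple root $\beta$ of $\Phi_\chi^+$ with $\alpha=w\beta>0$. We claim that the function $e_{-\beta}$ vanishes on $L_w\cap\{h_\alpha=0\}$. At points over $\mathfrak b_w$ it vanishes because $e_{-\beta}\in[\mathfrak b_w,\mathfrak b_w]$. Every other point is a translate of such a point by the upper unipotent subgroup of $\check H$. Since $\beta$ is simple, this translation changes $e_{-\beta}$ by an element of $\Ql h_\beta+\fn_+$, which vanishes on the locus in question. This proves the claim. So $h_\alpha$ is invertible on $\sD_w[e_{-\beta}^{-1}]$. Finally, $h_\alpha\in\fm$ and $e_{-\beta}\notin\fm$.

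(b) By \eqref{eq:vanish}, the functions $e_\gamma$ with $\gamma\in\Phi_\chi^-$ are coordinates on the generic fiber of $L_w$. Under the stated condition they are also coordinates over the generic point of $\{h_\alpha=0\}$. So $L_w$ dominates $\Spec R_w$, and $L_w\cap\{h_\alpha=0\}$ dominates $\Spec R_w/(h_\alpha)$. Both targets contain $\fm$. By \eqref{eq:pole}, the elements of $R\setminus\fm$ act injectively on $\sD_w$ and on $\sD_w/h_\alpha\sD_w$. Now use the faithful flatness of $\hat R$ over $R_\fm$.
\end{proof}

\subsection{The extension problem}
\begin{proposition}\label{pr:ext}
The isomorphism $\sH_{w_*}\cong\sD_{w_*}$ extends uniquely to an isomorphism of graded $\fG\otimes S$-modules $\sH\cong\sD$.
\end{proposition}
\begin{proof}
\emph{Step 1: A map to the completion.} We have $\hat\sD=R\Gamma_I(\mathcal C)[d]$, where $\mathcal C=R\Gamma(Y,F)\otimes_R\hat R$. By properness, $\mathcal C$ has finitely generated cohomology over $\hat R$, so it is derived $\fm$-complete. The module $\sD_w$ is $I$-torsion. For $w\ne w_*$, Lemma~\ref{lem:compl}(a) therefore gives
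\[
\Ext^*_R(\sD_w,\hat\sD)=\Ext^{*+d}_{R_\fm}\big((\sD_w)_\fm,\mathcal C\big)=0 .
\]
By Proposition~\ref{pr:graded}, $\Ext_R^*(\sH/\sH_{w_*},\hat\sD)=0$. So the given map extends uniquely to an $R$-linear map $\phi\colon\sH\to\hat\sD$. As $\sD\subset\hat\sD$, this also proves the uniqueness in the proposition.

The elements of $\fG$ and the degree operator act on $\hat\sD$, and their commutators with $R$ lie in $R$. The commutator of any of them with $\phi$ is thus $R$-linear, and it vanishes on $\sH_{w_*}$. Hence it is zero.

\emph{Step 2: The map is diagonal.} By Proposition~\ref{pr:graded} we may identify
\[
\sH[\delta^{-1}]=\bigoplus_w\sD_w[\delta^{-1}]=\sD[\delta^{-1}].
\]
The map $\phi$ sends the $w$-th summand to $\hat\sD_w[\delta^{-1}]$.

Over $S[\delta^{-1}]$, the cell $L_w$ is identified with $\Spec R_w$, and it is a torsor under the upper unipotent subgroup of $\check H$. The ideal $I$ cuts it out transversally, and $\fN^1_+$ spans a maximal isotropic subbundle of $\mathcal E$ along it. So the common kernel of $I$ and $\fN_+^1$ in $\sD_w[\delta^{-1}]$ is $R_w[\delta^{-1}]v_w$. These conditions are $R$-linear and commute with flat base change. Thus $\phi(v_w)=c_wv_w$ with $c_w\in\hat R_w[\delta^{-1}]$.

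The vector fields from $\fN_+^0$ kill $c_w$, so $c_w$ depends only on $t$. The degree operator kills $c_w$ too, because $v_w$ has the same degree on both sides. Hence $c_w\in S[\delta^{-1}]$ is homogeneous of degree zero. The map $\phi$ is multiplication by $c_w$ on $\sV_w$, and $c_{w_*}=1$.

\emph{Step 3: The $c_w$ have no poles.} Fix $\alpha>0$ and $\fp=(h_\alpha)$. If $w^{-1}\alpha\notin\Phi_\chi^+$, then $w$ is either the only member of its pair in $\mathfrak c$, or the larger member. So $(\sD_w)_\fp$ is a saturated submodule of both $\sH_\fp$ and $\sD_\fp$. Flatness and Lemma~\ref{lem:compl}(b) give
\begin{equation}\label{eq:sat}
\sV_w\cap\hat\sD_\fp=(\sD_w)_\fp .
\end{equation}
In particular, $c_w\in S_\fp$.

It remains to treat $w'$ with $\beta=w'^{-1}\alpha\in\Phi_\chi^+$. Put $w=s_\alpha w'$, and let $\sH'\subset\sH_\fp$ and $\sD'\subset\sD_\fp$ be the summands for the pair $\{w,w'\}$. Both are extensions of $(\sD_{w'})_\fp$ by $(\sD_w)_\fp$. We claim that
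\begin{equation}\label{eq:incl}
a\phi(\sH')\subset\sD'\qquad\text{whenever }a\in S_\fp\text{ and }ac_{w'}\in S_\fp .
\end{equation}
Indeed, given $y\in\sH'$, choose $y'\in\sD'$ with the same $w'$-component as $a\phi(y)$. Then $a\phi(y)-y'$ lies in the left side of \eqref{eq:sat}, hence in $\sD'$.

Suppose that $c_{w'}$ has a pole at $\fp$, and take $a=c_{w'}^{-1}$. Let $t$ be the generic point of $\{h_\alpha=0\}$, and let $\Bbbk=\Bbbk(t)$. After tensoring with $\Bbbk$, the map $a\phi$ is zero on the submodule and the identity on the quotient. So $\sD_{w'}\otimes\Bbbk$ is a direct summand of $\sD\otimes\Bbbk$ as an $R$-module.

To see that this is impossible, take the derived fibers of both modules at $\xi_0=w'^{-1}t\in\fh^*(\Bbbk)$. The derived fiber of $\sD\otimes\Bbbk$ is, up to shift, that of $R\Gamma(Y_t,F)$. It is finite-dimensional by properness.

On the other hand, the preimage of $\xi_0$ in $Y_t$ is a projective line. It meets $U_{w'}$ in the orbit of $p_{w'}(t)$ under the root subgroup of $\beta$, which is an affine line contained in $L_{w'}$. The derived fiber of $\sD_{w'}\otimes\Bbbk$ is therefore the cohomology of a coherent complex on the affine scheme $U_{w'}\otimes\Bbbk$ whose support is this line. It is infinite-dimensional, a contradiction.

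So every $c_w$ is a polynomial of degree zero, that is, a constant. By \eqref{eq:incl} with $a=1$, we have $\phi(\sH_\fp)\subset\sD_\fp$ at all primes of height one. Hence $\phi(\sH)\subset\sD$.

\emph{Step 4: The $c_w$ are nonzero.} Suppose not, and let $w'$ be maximal with $c_{w'}=0$. Choose a simple root $\beta$ of $\Phi_\chi^+$ with $\alpha=w'\beta>0$. Put $w=s_\alpha w'>w'$ and $\fp=(h_\alpha)$. Then $c_w\ne0$, and
\[
\phi(\sH')\subset\sD'\cap\sV_w=(\sV_w^{\min})_\fp .
\]
So the projection of $\sH_\fp$ to $\sV_w$ lies in $(\sV^{\min}_w)_\fp$.

For the Borel subgroup with $\Phi'_+=w\Phi_+$, the stratum of $w$ is closed. The projection of $\sH(B')$ to $\sV_w$ is therefore a multiple of $\sV_w^{\max}$. Lemma~\ref{lem:borel}(a) now gives $h_\alpha^j(\sV_w^{\max})_\fp\subset(\sV_w^{\min})_\fp$ for some $j$.

Consider the vectors $y_i=(e_{-\beta}\pt)^iv_w$, which belong to a basis of $\sV_w^{\min}$. Since $\beta$ is simple, they are killed by $\fN_+^1$, by $\fN_+^2$, and by every $e_\gamma\in\fN_+^0$ with $\gamma\ne\beta$. By \eqref{eq:verma}, $e_\beta y_i$ is a constant multiple of $h_\alpha y_{i-1}$. Hence $h_\alpha^{-i}y_i\in\sV_w^{\max}$ for all $i$. For $i>j$ this is a contradiction.

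Thus $\phi$ is an isomorphism on every graded piece, and hence an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:borel}]
The action is Proposition~\ref{pr:action}. Propositions~\ref{pr:blocks} and \ref{pr:ext} give the equivariant isomorphism, and we reduce it modulo $\ft$. Any graded isomorphism preserves the summands $\sV_w$ and is a scalar on each $\sD_{w_*}$. So the uniqueness follows from Proposition~\ref{pr:ext}.
\end{proof}

\section{Parabolic subgroups}\label{sec:par}

We now take Whittaker coinvariants on both sides of Theorem~\ref{thm:borel}. Cohomology in this section is not equivariant.

\subsection{Reduction of the dual variety}
Let $\mathfrak l=\operatorname{Lie}\check M$ and $\fg=\fu_-\oplus\mathfrak l\oplus\fu_+$, and let $Z$ be the center of $\check M$. Let $A$ be the unipotent group with Lie algebra $\fa=\mathfrak l\cap\fn_-$, and fix a nondegenerate character $\zeta$ of $\fa$. Extend $\zeta$ to $\fA=\fa\otimes H^*(C)\subset\fG$ by integration over $C$.

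The Whittaker coinvariants of a $\fG$-module $\mathsf N$ are $\mathrm{Wh}(\mathsf N)=\mathsf N/(\fA-\zeta)\mathsf N$. They form a module over
\[
\mathcal A_P=\{u\in U(\fG):u\mathfrak J\subset\mathfrak J\}/\mathfrak J,\qquad \mathfrak J=(\fA-\zeta)U(\fG).
\]

Identify $\fg^*$ with $\fg$, and $\zeta$ with a principal nilpotent $e_M\in\mathfrak l\cap\fn_+$. Kostant's slice theorem \cite{Ko} gives
\[
A\times\Sigma\cong e_M+\fa^\perp,\qquad \Sigma=e_M+\mathfrak l^f+\fu_++\fu_-,
\]
where $f$ is the opposite nilpotent in an $\mathfrak{sl}_2$-triple containing $e_M$. Inside $X^\vee$, put
\[
X_P^\vee=\xi^{-1}(\Sigma)\cong\xi^{-1}(e_M+\fa^\perp)/A,\qquad L_P=\xi^{-1}(e_M+\fu_+)=L\cap\xi^{-1}(e_M+\fa^\perp).
\]
The variety $X_P^\vee$ is smooth and symplectic. Over it, $\fA^1$ spans an isotropic subbundle of $\mathcal E$. So the restriction of $\Ov/\fA^1\Ov$ is a spinor bundle for $(X_P^\vee)^\chi$, which we again denote by $\Ov$.

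The torus $Z$ has one fixed point in $X_P^\vee$ for each $w\in W/W_M$, with tangent space $\fu_+\oplus\fu_-$. The set $L_P$ is the union of their attracting cells. As in Section~\ref{sec:dual}, the local cohomology of a vector bundle on $(X_P^\vee)^\chi$ along $L_P$ is concentrated in degree $d-\dim A$. By the same weight computation, the right side of Theorem~\ref{thm:par} has the $Z$-character of
\begin{equation}\label{eq:charP}
\bigoplus_{w\in W/W_M}\lambda_w|_Z\otimes\Sym H^*(C,\fu_{-,\chi}).
\end{equation}

\begin{lemma}\label{lem:wh}
We have $\mathrm{Wh}\,H^d_L\big((X^\vee)^\chi,F\big)\cong H^{d-\dim A}_{L_P}\big((X_P^\vee)^\chi,\Ov\otimes\cO(\cM)\big)$.
\end{lemma}
\begin{proof}
The functions $\fa\pt-\zeta$ cut out $A\times(X_P^\vee)^\chi$ transversally, and this subvariety meets $L$ in $\{1\}\times L_P^\chi$. By the Koszul complex and $A$-equivariance, the coinvariants of $\fa\pt$ are
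\[
H^{\dim A}_{\{1\}}(A,\cO)\otimes H^{d-\dim A}_{L_P}\big((X_P^\vee)^\chi,F\big).
\]
This local cohomology is exact on vector bundles, so taking coinvariants of $\fA^1$ replaces $F$ by $F/\fA^1F$. The first factor is free of rank one over $U(\fa)$, so taking coinvariants of $\fa$ removes it.
\end{proof}

The lemma defines the action of $\mathcal A_P$ on the dual side. In particular, functions on $\Sigma^\chi$ act by multiplication.

\subsection{Reduction of the Eisenstein series}
Let $E_P$ be the direct image of $\IC\otimes\cL_\chi$ from $\Bt_P$, and let $\hat H^*_c(QM_P,\chi)$ be its constant term, centered as before. Put $B_M=B\cap M$. We use the composition theorem of \cite{BG}: the proper map
\[
s\colon\Bt_P\times_{\Bun_M}\Bb_{B_M}\to\Bb_B
\]
takes the product of the two $\IC$ sheaves, suitably shifted, to $\IC$. Hence the fundamental class $\IC\to\mathbb D[-\dim]$ of $\Bb^\nu_{B_M}$, where $\mathbb D$ is the dualizing complex, induces a morphism $\pi^\nu$ from $E^\nu$ to a shift of $E_P$. Let $\pi=\sum_\nu\pi^\nu$.

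\begin{lemma}\label{lem:trace}
After rescaling the $\pi^\nu$, we have $\pi\circ J(u)=\zeta(u)\pi$ for all $u\in\fA$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a simple root of $\check M$, and let $\iota\colon C\times\Bb^\nu_B\to C\times\Bb_B^{\nu-\alpha}$ add a zero at $x$. By Proposition~\ref{pr:action}(a), the operators $J(e_{-\alpha}\otimes a)$ are the K\"unneth components of a morphism
\[
f_\alpha\colon\iota_*(\Ql\boxtimes\IC)\to\Ql\boxtimes\IC[2].
\]
It is nonzero, since $e_{-\alpha}$ acts nontrivially on the top vector of the open stratum, for any $\cM$.

The second component $j$ of $\iota$ is finite with image in the boundary, so $j^!\IC[1]$ lies in nonnegative perverse degrees. By adjunction, $f_\alpha$ is a map from the simple perverse sheaf $\Ql[1]\boxtimes\IC$ to $j^!\IC[1]$. Such a map is determined at the generic point. There $\iota$ is a codimension two embedding of smooth stacks, and the map is a multiple of the Gysin map. So $f_\alpha$ is the unique morphism of its type up to a scalar.

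In particular, $f_\alpha$ is a nonzero multiple of the morphism induced through $s$ by the corresponding morphism for $M$. The composite of the latter with the fundamental class of $\Bb_{B_M}^{\nu-\alpha}$ is a nonzero multiple of the fundamental class of $\Bb_{B_M}^\nu$, as one sees at the generic point. Thus
\[
\pi^{\nu-\alpha}\circ J(e_{-\alpha}\otimes a)=b_\alpha(\nu)\,\zeta(e_{-\alpha}\otimes a)\,\pi^\nu,\qquad b_\alpha(\nu)\ne0 .
\]
The set of $\nu$ with $\pi^\nu\ne0$ is stable under subtracting the roots $\alpha$. The operators $J(e_{-\alpha}\pt)$ commute, so on this set
\[
b_\alpha(\nu)\,b_{\alpha'}(\nu-\alpha)=b_{\alpha'}(\nu)\,b_\alpha(\nu-\alpha').
\]
We can therefore rescale the $\pi^\nu$ to make all these constants equal to $1$. The elements $e_{-\alpha}\otimes a$ generate $\fA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
By Lemma~\ref{lem:trace}, $\pi$ induces a map
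\begin{equation}\label{eq:last}
\mathrm{Wh}\,\hat H^*_c(QM,\chi)\to\hat H^*_c(QM_P,\chi).
\end{equation}
We show that it is bijective.

The generic point of a component of $\Bun_M$ has a $B_M$-reduction of some degree $\nu$. The projective map from $\Bb^\nu_{B_M}$ to this component is then surjective. A power of a relatively ample class gives a section of the trace map to the constant sheaf. Hence $\pi^\nu$ is a split surjection onto the corresponding summand of $E_P$, and \eqref{eq:last} is surjective.

By Theorem~\ref{thm:borel} and Lemma~\ref{lem:wh}, the source of \eqref{eq:last} has character \eqref{eq:charP}. For the target we repeat the proof of Proposition~\ref{pr:strata}, with strata indexed by $W/W_M$. Step 1 applies unchanged and gives purity.

By \cite[Theorem 1.12]{BFGM}, the trace function of $E_P$ is the classical series multiplied by the $L$-function of $\fu_-$. The factors of this $L$-function are the $L(\chi^{-\gamma},q^{j_\gamma-1}z^{-\gamma})$, where $\gamma$ runs over the roots of $\fu_+$. Here $j_\gamma$ is the weight of $\gamma$ under half the principal cocharacter of $\check M$, so its class modulo $\mathbb Z$ depends only on $\gamma|_Z$. For a minimal coset representative $w$, the Gindikin--Karpelevich formula replaces $j_\gamma-1$ by $j_\gamma$ at the roots with $w\gamma<0$.

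Each stratum thus contributes one shifted $L$-function for every root of $\fu_+$, with top weight $\lambda_w|_Z$. By purity, the target also has character \eqref{eq:charP}. The weight spaces are finite-dimensional, so \eqref{eq:last} is an isomorphism. It gives the action of $\mathcal A_P$ on $\hat H^*_c(QM_P,\chi)$, and the theorem follows from Theorem~\ref{thm:borel} and Lemma~\ref{lem:wh}.
\end{proof}

\begin{thebibliography}{FFKM}
\bibitem[AJS]{AJS} H. H. Andersen, J. C. Jantzen and W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[BFGM]{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8 (2002).
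\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[BT]{BT} T. M. Botta and S. Tamagni, \emph{Quasimap critical cohomology, Coulomb branches, and quantum groups}, arXiv:2608.29400.
\bibitem[Ch]{Ch} I. Chaban, \emph{Symplectic duality for the constant term of the geometric Eisenstein series}, arXiv:2606.20277.
\bibitem[DG]{DG} V. Drinfeld and D. Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016).
\bibitem[FFKM]{FFKM} B. Feigin, M. Finkelberg, A. Kuznetsov and I. Mirkovi\'c, \emph{Semiinfinite flags II. Local and global intersection cohomology of quasimaps' spaces}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
\bibitem[FK]{FK} M. Finkelberg and A. Kuznetsov, \emph{Global intersection cohomology of quasimaps' spaces}, Int. Math. Res. Not. (1997).
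\bibitem[Ga]{Ga} D. Gaitsgory, \emph{The semi-infinite intersection cohomology sheaf II: the Ran space version}, arXiv:1708.07205.
\bibitem[Gi]{Gi} V. Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. 131 (1998).
\bibitem[Ka]{Ka} A. Kaushik, \emph{The cohomology of Hyperquot schemes on curves via shifted Yangians in type A}, arXiv:2603.16691.
\bibitem[KO]{KO} D. Kazhdan and A. Okounkov, \emph{$L$-function genera and applications}, arXiv:2311.17747.
\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem[La]{La} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.
\bibitem[Li]{Li} S. Liu, \emph{Automorphic commutator relations in relative geometric Langlands}, arXiv:2610.05781.
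\bibitem[MN]{MN} A. Marian and A. Negu\c t, \emph{The cohomology of the Quot scheme on a smooth curve as a Yangian representation}, arXiv:2307.13671.
\bibitem[Ri]{Ri} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[Wa]{Wa} Z. Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.
\end{thebibliography}
\end{document}
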